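\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{assumptions}{Assumptions}

\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\br}{br}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Herm}{Herm}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\TT}{\mathbb T}
\newcommand{\B}{\mathbb B}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\hs}[1]{\|#1\|_{\mathrm{HS}}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title[The Anderson Transition for Wegner Orbital Models on Trees]{The Location of the Anderson Transition for Wegner Orbital Models on Trees}
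\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We locate the Anderson transition of Wegner's orbital model on the Bethe lattice and on other trees of bounded degree. The transition occurs where $\br(\TT)\,\E\sqrt\rho=1$. Here $\br(\TT)$ is the branching number of the tree, and $\rho$ is the normalized local density of states of a single random matrix with absorption. The spectrum is purely absolutely continuous above this threshold and singular below it. On the Bethe lattice it is pure point below it. For GOE and GUE potentials we prove this at bulk energies as the number of orbitals grows. This establishes, for the random operator itself, the critical coupling that Efetov and Zirnbauer obtained from the supersymmetric sigma model. For Lorentzian potentials with separate channels on each edge, the criterion is exact for every number of channels and gives the mobility edges in closed form.
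\end{abstract}

\maketitle

\section{Introduction}

Let $\TT$ be an infinite tree in which every vertex has at most $D$ neighbors. The basic example is the Bethe lattice $\B$ of connectivity $K\ge2$, in which all degrees equal $K+1$. We pick a root $0$ and write $|x|$ for the distance from $x$ to $0$. A cutset is a finite set $\Pi\not\ni0$ that meets every infinite self-avoiding path from $0$. The branching number \cite{Ly} and the growth rate of $\TT$ are
\[
\br(\TT)=\sup\Big\{b\ge1:\ \inf_\Pi\sum_{x\in\Pi}b^{-|x|}>0\Big\},\qquad
\gr(\TT)=\limsup_{n\to\infty}\#\{x:|x|=n\}^{1/n}.
\]
They do not depend on the root. One has $\br(\TT)\le\gr(\TT)$ and $\br(\B)=\gr(\B)=K$.

We treat two symmetry classes together. Let $\FF=\RR$ if $\beta=1$ and $\FF=\CC$ if $\beta=2$. We write $\Herm(M)$ for the self-adjoint $M\times M$ matrices over $\FF$, and the words Hermitian and rotation will always refer to self-adjoint and unitary matrices over $\FF$. On $\ell^2(\TT,\CC^M)$, the Hilbert space of the strip $\TT\times\{1,\dots,M\}$, we study the random operator
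\begin{equation}\label{H}
(Hu)(x)=t\sum_{x'\sim x}J_{xx'}J_{x'x}^*\,u(x')+V(x)u(x).
\end{equation}
The $V(x)\in\Herm(M)$ are independent and identically distributed, $t>0$, and the $J_{xx'}:\FF^m\to\FF^M$ are fixed isometries. Thus each edge carries $m$ channels. If $M=m$, $J_{xx'}=1$ and $V(x)$ is a GOE or GUE matrix, this is Wegner's $m$-orbital model \cite{Weg}, in the form considered in \cite{KS}.

Abou-Chacra, Anderson and Thouless \cite{AAT} predicted that on the Bethe lattice a mobility edge separates extended from localized states. For $M=1$, absolutely continuous spectrum at weak disorder was proved by Klein \cite{K}; see \cite{JLW} for a recent proof. Aizenman and Warzel \cite{AW} found nearly complementary criteria for the two phases in terms of fractional moments of the Green's function. For large $K$, Bapst \cite{Ba} found the asymptotics of the threshold, and Aggarwal and Lopatto \cite{AL} established mobility edges. On the Bethe strip, Klein and Sadel \cite{KS} obtained purely absolutely continuous spectrum when the disorder is small depending on the width, and Shamis \cite{Sh} extended the resonance method of \cite{AW}. Peled, Schenker, Shamis and Sodin \cite{PSSS} proved localization for the Gaussian orbital model on $\ZZ^d$ when, in the normalization below, $t\sqrt m$ is small. Extended states on $\ZZ^d$, $d\ge3$, at weak disorder were announced in \cite{OAI}. These results do not say where the transition lies on a given tree.

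For many orbitals there is a precise prediction. The model is expected to be described by the supersymmetric nonlinear sigma model, which Efetov \cite{E1,E2} and Zirnbauer \cite{Z} analyzed on the Bethe lattice. In the unitary class they found that the critical coupling solves an explicit equation in Bessel functions; see \cite[(16), (18)]{TM}. We prove that the spectral type of $H$ changes at exactly this coupling. We also treat the orthogonal class and arbitrary trees, and we solve a companion model without taking any limit.

\begin{assumptions}
The operator \eqref{H} is one of the following.
\begin{enumerate}
\item[(I)] \emph{The Gaussian model.} Here $M=m$, $J_{xx'}=1$, and $t^2=\tau/m$ for a fixed $\tau>0$. The density of $V(x)$ is proportional to $\exp(-\frac{\beta m}4\Tr V^2)$.
\item[(II)] \emph{The Lorentzian model.} Here $M\ge Dm$, and for each $x$ the ranges of the $J_{xx'}$ are mutually orthogonal. The density of $V(x)$ is proportional to $\det(\gamma^2+V^2)^{-1-\beta(M-1)/2}$ for a fixed $\gamma>0$.
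\end{enumerate}
\end{assumptions}

Let $\{x_j\}$ be the $\mathrm{Sine}_\beta$ process with intensity $1/\pi$, that is, the bulk limit of the GOE or GUE eigenvalues. Let $g_j$ be independent standard Gaussians in $\FF$. For $y>0$ put
\begin{equation}\label{rhoy}
\rho_y=\sum_j\frac{y\,|g_j|^2}{x_j^2+y^2},\qquad \Phi(y)=\E\sqrt{\rho_y}.
\end{equation}
The function $\Phi$ is continuous and increases strictly from $0$ to $1$. For $\beta=2$,
\begin{equation}\label{bessel}
\Phi(y)=2\sqrt{\frac y\pi}\left[\Big(\cosh2y-\frac{\sinh2y}{4y}\Big)K_0(2y)+K_1(2y)\sinh2y\right].
\end{equation}

\begin{theorem}\label{main}
Consider the Gaussian model. Let $I\subset(-2,2)$ be a compact interval of positive length, and set
\[
\varphi(E)=\Phi(y(E)),\qquad y(E)=\tau(1-E^2/4).
\]
For all sufficiently large $m$ the following hold with probability one.
\begin{enumerate}
\item[(i)] If $\br(\TT)\varphi>1$ on $I$, then $I\subset\sigma(H)$ and the spectrum in $I$ is purely absolutely continuous.
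\item[(ii)] If $\br(\TT)\varphi<1$ on $I$, then the spectrum in $I$ is purely singular.
\item[(iii)] If $\gr(\TT)\varphi<1$ on $I$, then the spectrum in $I$ is pure point.
\end{enumerate}
\end{theorem}

On $\B$ the critical value $y_c$ is defined by $K\Phi(y_c)=1$. With \eqref{bessel} this is the Efetov--Zirnbauer equation for the coupling $g=2y$. For $K=2$ its solution is $g_c\approx0.068$ \cite{TM}.

In the normalization of \cite{KS} the model is $H_\lambda=\frac12\Delta\otimes1+\lambda\mathcal V$, with GOE entries of variance $\frac12$ off the diagonal. Then $H_\lambda=\lambda\sqrt{m/2}\,H$ with $\tau=1/(2\lambda^2)$, so the phase boundary is an ellipse.

\begin{cor}
Let $\lambda_c=(2y_c)^{-1/2}$, let $\lambda>0$, and let $I\subset(-1,1)$ be a compact interval. For large $m$, the spectrum of $H_\lambda$ on the Bethe strip in the interval $\lambda\sqrt{2m}\,I$ is almost surely purely absolutely continuous if $e^2+(\lambda/\lambda_c)^2<1$ for all $e\in I$. It is almost surely pure point if $e^2+(\lambda/\lambda_c)^2>1$ for all $e\in I$.
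\end{cor}

For the Lorentzian model, let $U$ be a COE ($\beta=1$) or CUE ($\beta=2$) matrix of size $m+1$. Split it into blocks, where the index $0$ refers to the first $m$ coordinates and $1$ to the last one. For $|a|<1$ and $0<T\le1$ put
\begin{equation}\label{rhom}
\begin{gathered}
r(a)=U_{11}+aU_{10}(1-aU_{00})^{-1}U_{01},\qquad \varrho(a)=\frac{1-|r(a)|^2}{|1-r(a)|^2},\\
\Phi_m(T)=\E\sqrt{\varrho\big(\sqrt{1-T}\big)}.
\end{gathered}
\end{equation}
The function $\Phi_m$ is continuous and strictly increasing, with $\Phi_m(0+)=0$ and $2/\pi\le\Phi_m(1)<1$. If $\mathbf K(k)$ is the complete elliptic integral of the first kind with modulus $k$, then
\begin{equation}\label{elliptic}
\Phi_1(T)=c_\beta\sqrt T\,\mathbf K\big(\sqrt{1-T}\big),\qquad c_1=4/\pi^2,\quad c_2=1/2 .
\end{equation}

\begin{theorem}\label{exact}
Consider the Lorentzian model with any $m\ge1$ and $t,\gamma>0$, and set
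\[
\varphi(E)=\Phi_m(T(E)),\qquad T(E)=\frac{4t^2\gamma^2}{|(E+i\gamma)^2-t^2|^2}.
\]
Then statements (i)--(iii) of Theorem~\ref{main} hold with probability one for every compact interval $I\subset\RR$ of positive length.
\end{theorem}

\begin{cor}\label{cassini}
On $\B$, let $T_c\in(0,1)$ solve $K\Phi_m(T_c)=1$. Almost surely the Lorentzian model has purely absolutely continuous spectrum filling the set
\[
\big\{E\in\RR:\ |(E+i\gamma)^2-t^2|<2t\gamma/\sqrt{T_c}\big\},
\]
and the rest of its spectrum is pure point.
\end{cor}

Scattering networks on trees of this type were studied in the physics literature by Shapiro \cite{Sha} and by Chalker and Siak \cite{CS}. Both theorems also apply to the infinite clusters of Bernoulli percolation on $\B$, for which $\br=\gr=pK$ \cite{Ly}. They place the quantum percolation threshold at $p=1/(K\varphi(E))$.

Theorem~\ref{main} is asymptotic. At a given $m$ it leaves open small neighborhoods of the critical energies and of $\pm2$, as well as the region $|E|>2$. Corollary~\ref{cassini} has no such exceptions.

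The main object in the proofs is a weighted norm. A branch of the tree passes to its parent a self-energy matrix $\Sigma$ and a wave amplitude $u$, which are strongly correlated. We measure the amplitude by
\begin{equation}\label{N}
N(\Sigma,u)=\|(1-\zeta\Sigma)^{-1}u\|,\qquad
\zeta=\begin{cases}\frac12\big(-E+i\sqrt{4-E^2}\big)&\text{(Gaussian)},\\ -(E+i\gamma)^{-1}&\text{(Lorentzian)}.\end{cases}
\end{equation}
Crossing a vertex multiplies $N^2$ by a local density of states. By a M\"obius symmetry, the law of this factor does not depend on what the vertex receives. The symmetry is exact in the Lorentzian model, and in the Gaussian model it emerges as $m\to\infty$. So $\log N$ is a random walk along each path, and the tree problem resembles the one for random walks in random environments solved by Lyons and Pemantle \cite{LP}. The idea that rare amplifying paths produce absolutely continuous spectrum is due to Aizenman and Warzel \cite{AW}. The symmetry is familiar in chaotic scattering \cite{Br}, and its scalar form is related to \cite{AW2}. No supersymmetry is used.

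Section~\ref{sec-rec} sets up the recursion for the Green's function. Section~\ref{sec-ldos} identifies the factor contributed by one vertex and proves the stated properties of $\Phi$ and $\Phi_m$. Section~\ref{sec-path} treats a finite path. In Section~\ref{sec-inst} we show that Hermitian solutions of the recursion are unstable when $\br(\TT)\varphi>1$. The theorems are proved in Section~\ref{sec-proofs}.

\section{The recursion for the matrix Green's function}\label{sec-rec}

For a square matrix $X$ we write $\re X=(X+X^*)/2$ and $\im X=(X-X^*)/2i$. We call $X$ dissipative if $\re X$ and $\im X$ are Hermitian over $\FF$ and $\im X\ge0$.

A \emph{step} at $z=E+i\eta$, $\eta\ge0$, has dissipative $m\times m$ inputs $\Sigma^{(1)},\dots,\Sigma^{(d)}$, where $d<D$. It uses isometries $J_0,\dots,J_d$ as in the Assumptions and a potential $V$ independent of the inputs. It produces
\begin{equation}\label{step}
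\begin{gathered}
S=\sum_{i\ge1}J_i\Sigma^{(i)}J_i^*,\qquad R=(V-z-S)^{-1},\\
\Sigma'=t^2J_0^*RJ_0,\qquad A_i=tJ_0^*RJ_i .
\end{gathered}
\end{equation}
The inverse exists almost surely, because the determinant is a nonzero polynomial in $V$. The output $\Sigma'$ is dissipative, and
\begin{equation}\label{flux}
\im\Sigma'\ \ge\ \sum_iA_i\,(\im\Sigma^{(i)})\,A_i^*,\qquad\text{with equality if }\eta=0 .
\end{equation}

We use the following bounds of Aizenman, Peled, Schenker, Shamis and Sodin \cite[Theorem~1]{APSSS}. For Gaussian $V$, all $X\in\Herm(m)$, unit vectors $u\in\FF^m$, $h\ge1$ and intervals $I'$,
\begin{gather}
\PP\big(\|(V-X)^{-1}u\|\ge h\sqrt m\big)+\PP\big(\hs{(V-X)^{-1}}\ge hm\big)\le C/h,\label{apsss}\\
\E\,\#\{\text{eigenvalues of $V-X$ in }I'\}\le Cm|I'|,\label{wegner}
\end{gather}
where $C$ is an absolute constant. The next lemma reduces dissipative inputs to Hermitian ones.

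\begin{lemma}\label{cauchy}
Let $\im X\le0$ and $B\ge0$, and let $X-iB$ be invertible. Let $w$ be a standard Cauchy variable. For every seminorm $|\cdot|$ on matrices and every $s>0$,
\[
|(X-iB)^{-1}|^s\le\E\,|(X-wB)^{-1}|^s .
\]
\end{lemma}

\begin{proof}
If $(X-wB)v=0$ with $\im w>0$, taking the imaginary part of the quadratic form gives $Bv=0$. Then $(X-iB)v=0$, so $v=0$. Thus $(X-wB)^{-1}$ is rational in $w$ and has no poles in the upper half plane. The logarithm of its seminorm at $i$ is therefore at most its Poisson average over $\RR$. Now apply Jensen's inequality.
\end{proof}

\begin{lemma}\label{apriori}
Let $0<s<1$. There is a constant $C_s$ such that, for all $z$, all inputs and all $u\in\CC^m$,
\begin{equation}\label{ap}
\E\hs{\Sigma'}^s\le C_s,\qquad\E\|A_iu\|^s\le C_s\|u\|^s,\qquad\E\|R\|^s\le C_sm^s .
\end{equation}
The last bound holds for every dissipative $S$. In the Gaussian model $C_s$ does not depend on $m$. Moreover, if some input is not Hermitian, then almost surely $\Sigma'$ is not Hermitian.
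\end{lemma}

\begin{proof}
By Lemma~\ref{cauchy} with $B=\eta+\im S$, it suffices to prove \eqref{ap} with $z+S$ replaced by an arbitrary $X\in\Herm(M)$. In the Gaussian case this follows from \eqref{apsss}. The Lorentzian density changes by a bounded factor under $V\mapsto V+v$, $0\le v\le1$. Averaging over $v$ gives \eqref{wegner} with a constant depending on $M$ and $\gamma$. Hence $\PP(\|R\|\ge h)\le C/h$, and \eqref{ap} follows.

For $0\ne u\in\FF^m$, the vector $A_iu$ is a rational function of $V$. It is not identically zero: take $V=vV_0$ with $J_0^*V_0^{-1}J_iu\ne0$ and $v$ large. So $A_iu\ne0$ almost surely, and \eqref{flux} gives the last claim.
\end{proof}

A random dissipative matrix $\Sigma$ is \emph{$c$-admissible} if its law is invariant under conjugation by rotations and $\E\hs\Sigma^{1/2}\le c$. It is \emph{admissible} if this holds with $c=C_{1/2}$. Admissibility is preserved under limits in law and under $\Sigma\mapsto\re\Sigma$.

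For $\eta>0$, let $G(x,x';z)$ be the $M\times M$ blocks of $(H-z)^{-1}$. Let $R_x(z)$ be the $(x,x)$ block of the resolvent of $H$ restricted to $x$ and its descendants. If $x$ has parent $x^-$, put $\Sigma_x=t^2J_{xx^-}^*R_xJ_{xx^-}$. By Schur's formula, $R_x$ and $\Sigma_x$ are produced by a step whose inputs are the matrices $\Sigma_{x'}$ of the children of $x$. In the same way $G(0,0;z)=R_0=(V(0)-z-S_0)^{-1}$, where $S_0$ collects the children of the root. Along the path $0,x_1,\dots,x_n=x$ the resolvent identity gives
\begin{equation}\label{product}
G(0,x;z)=(-1)^n\,\mathcal B_x\;tJ_{xx^-}^*R_x,\qquad \mathcal B_x=R_0J_{0x_1}A_{x_1}\cdots A_{x_{n-1}} .
\end{equation}
Here $A_{x_j}$ is the matrix $A_i$ of the step at $x_j$ that belongs to the child $x_{j+1}$.

Each $\Sigma_x(z)$ is admissible. To see the invariance, conjugate all potentials in the Gaussian model. In the Lorentzian model, conjugate $V(x)$ by a rotation of the range of $J_{xx^-}$.

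Call $E$ \emph{regular} if the limits $R_x(E+i0)$ exist almost surely for all $x$. By the theorems of Fatou and Fubini, almost every $E$ is regular. At a regular energy the $\Sigma_x(E+i0)$ are admissible, and \eqref{step}, \eqref{flux} and \eqref{product} hold almost surely with $\eta=0$.

\section{The local density of states at a vertex}\label{sec-ldos}

To treat both models at once we use \emph{test sequences}. In the Gaussian model these are sequences of data with $m\to\infty$ and energies $E_m\to E\in(-2,2)$. In the Lorentzian model $m$ and $E$ stay fixed and only the other data vary. We usually suppress the index. Let $\rho$ denote $\rho_{y(E)}$ in the Gaussian model and $\varrho(\sqrt{1-T(E)})$ in the Lorentzian model, so that $\varphi(E)=\E\sqrt\rho$.

\begin{theorem}\label{onestep}
Along a test sequence, consider steps with deterministic Hermitian inputs of bounded Hilbert--Schmidt norm, and unit vectors $u\in\FF^m$. For fixed $\kappa\in(0,1]$ let
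\[
G_\kappa=(V-E-S-\kappa t^2\zeta J_0J_0^*)^{-1},\qquad v=J_1u .
\]
Then
\begin{equation}\label{ratio}
\frac{\|tJ_0^*G_\kappa v\|^2}{\|(1-\zeta S)^{-1}v\|^2}
=\frac1\kappa\,\frac{\im\ip v{G_\kappa v}}{\im\ip v{\zeta(1-\zeta S)^{-1}v}} .
\end{equation}
In the Gaussian model this quantity converges in law to $\rho_{\kappa y(E)}/\kappa$. In the Lorentzian model its law does not depend on the inputs or on $u$, and for $\kappa=1$ it is the law of $\rho$.
\end{theorem}

The equality in \eqref{ratio} is the resolvent identity. The other claims are proved in the next three subsections.

\subsection{M\"obius invariance}

The group $\mathrm{SL}(2,\RR)^n$ acts on pairs $(q,p)\in\CC^n\times\CC^n$, with the $j$-th factor acting on $(q_j,p_j)$. Identify an $n\times n$ matrix $W$ with its graph $\{(Wp,p)\}$. The action then reads $W\mapsto(aW+b)(cW+d)^{-1}$ with real diagonal $a,b,c,d$. Call a random dissipative $W$ \emph{$\zeta$-invariant} if its law is invariant under conjugation by rotations, and under every group element whose $n$ components all fix $\zeta$.

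\begin{lemma}\label{inv}
Let $W$ be $\zeta$-invariant and put $\xi=\im W_{11}/\im\zeta$.
\begin{enumerate}
\item[(i)] For $S\in\Herm(n)$ and $0\ne v\in\FF^n$, the ratio
\[
\im\ip v{W(1-SW)^{-1}v}\big/\im\ip v{\zeta(1-\zeta S)^{-1}v}
\]
has the law of $\xi$.
\item[(ii)] If $\xi>0$ almost surely, then $\E\xi^\sigma=\E\xi^{1-\sigma}$ for $0\le\sigma\le1$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $S$ is diagonal. Each map $w\mapsto w/(1-S_{jj}w)$ is a M\"obius map fixing $\zeta$, followed by a real affine map $w\mapsto c_j^2w+b_j$. Hence $W(1-SW)^{-1}$ has the law of $cWc+b$, and $\zeta(1-\zeta S)^{-1}=\zeta c^2+b$. So the ratio has the law of $\im\ip{cv}{Wcv}/(\|cv\|^2\im\zeta)$. Rotation invariance gives (i).

The law of $r=(W_{11}-\zeta)/(W_{11}-\bar\zeta)$ is invariant under multiplication by phases, and $\xi=(1-|r|^2)/|1-r|^2$ is the Poisson kernel. The circle averages of its powers $\sigma$ and $1-\sigma$ agree, by a M\"obius change of variable on the circle.
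\end{proof}

\subsection{The Lorentzian model}

We need two classical facts \cite{Br}. The Cayley transform $(V+i\gamma)(V-i\gamma)^{-1}$ is a circular ensemble. Inverses and principal submatrices of Lorentzian matrices are Lorentzian up to a shift and a scaling. In our notation they say that if $Y$ is $(V-E)^{-1}$ or a principal submatrix of it, then
\[
U=(Y-\zeta)(Y-\bar\zeta)^{-1}
\]
is a COE or CUE matrix. Since $V$ is rotation invariant, we may take the $J_i$ to be coordinate embeddings.

On the graph of $Y$ we have $q-\zeta p=U(q-\bar\zeta p)$. A group element fixing $\zeta$ multiplies $q_j-\zeta p_j$ by a phase, and $q_j-\bar\zeta p_j$ by the inverse phase. It therefore acts by $U\mapsto\Theta U\Theta$ with $\Theta$ diagonal and unitary. So $Y$ is $\zeta$-invariant.

Let $W$ be the compression of $(V-E-\kappa t^2\zeta J_0J_0^*)^{-1}$ to the orthogonal complement of the range of $J_0$. Its graph is obtained from that of $(V-E)^{-1}$ by imposing $p_0=\kappa t^2\zeta q_0$ on the block $0$ and then dropping this block. This operation commutes with the symmetries of the other coordinates, so $W$ is $\zeta$-invariant. The compression of $G_\kappa$ is $W(1-SW)^{-1}$. By Lemma~\ref{inv}, \eqref{ratio} has the law of $\im W_{11}/(\kappa\im\zeta)$.

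The entry $W_{11}$ depends only on a principal submatrix $Y$ of size $m+1$. For $\kappa=1$ the condition on the block $0$ reads
\[
q_0-\bar\zeta p_0=a\,(q_0-\zeta p_0),\qquad a=\frac{1-t^2|\zeta|^2}{1-t^2\zeta^2},
\]
and
\[
1-|a|^2=\frac{4t^2(\im\zeta)^2}{|1-t^2\zeta^2|^2}=T(E).
\]
Eliminating that block gives $(W_{11}-\zeta)/(W_{11}-\bar\zeta)=r(a)$. The law of $r(a)$ depends only on $|a|$, by the invariance $U\mapsto\Theta U\Theta$. This proves Theorem~\ref{onestep} for the Lorentzian model.

\subsection{The Gaussian model}

Throughout this subsection we work along a test sequence, with deterministic $S\in\Herm(m)$ satisfying $\hs S\le h$. Let $\lambda_j$ be the eigenvalues of $V-S$. We put
\[
x_j=m(\lambda_j-E_m)\im\zeta,\qquad z=E_m+\frac{iy}{m\im\zeta},\qquad G=G(y)=(V-S-z)^{-1}.
\]
A minor of $V$ of bounded codimension is again Gaussian after a rescaling by $1+O(1/m)$. So the results below apply to such minors as well.

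We first need a local law with no logarithmic loss. It follows from a standard integration by parts.

\begin{lemma}\label{locallaw}
Let $\omega=\frac1m\Tr G$ and $Q=m^{-2}\hs G^2$. For large $y$,
\[
\limsup_m\E\big(|\omega-\zeta|^2+Q\big)\le C/y .
\]
\end{lemma}

\begin{proof}
Let $V$ be a Gaussian vector with covariance $\sigma^2\cdot1$, and let $F$ be a smooth vector field, bounded together with its derivative $F'$. Two integrations by parts give
\[
\E|V\cdot F-\sigma^2\operatorname{div}F|^2\le\sigma^2\E\|F\|^2+\sigma^4\E\hs{F'}^2 .
\]
Apply this on $\Herm(m)$ with $\sigma^2=2/(\beta m)$ and $F=G$. Here $F'(X)=-GXG$, so $\hs{F'}\le\hs G^2$. With $P=1+z\omega+\omega^2$ we have
\[
\tfrac1m\big(\Tr VG-\sigma^2\operatorname{div}F\big)=P+\tfrac1m\Tr SG+\tfrac{2-\beta}{m^2}\Tr G^2 .
\]
The last two terms are bounded by $h\sqrt Q$ and $Q$. Hence
\[
\|P\|_{L^2}\le C\big(\|Q\|_{L^2}^{1/2}+\|Q\|_{L^2}\big).
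\]
On the other hand $Q=\im\omega\,\im\zeta/y\le C(1+|P|)/y$. For large $y$ these two bounds give $\|Q\|_{L^2}\le C/y$ and $\|P\|_{L^2}^2\le C/y$. As a polynomial in $\omega$, $P$ has roots tending to $\zeta$ and $\bar\zeta$. Since $\im\omega>0$, it follows that $|\omega-\zeta|\le C|P|+o(1)$.
\end{proof}

\begin{lemma}\label{sine}
The point process $\{x_j\}$ converges in law to the $\mathrm{Sine}_\beta$ process with intensity $1/\pi$.
\end{lemma}

\begin{proof}
We use the fixed energy universality theorem of Landon, Sosoe and Yau \cite[Theorem~2.2 and the remark after it]{LSY}, with the following choice of scales. Let $X$ be deterministic and bounded in norm, and let $\omega_X(z)=\frac1m\Tr(X-z)^{-1}$. Suppose that $c\le\im\omega_X\le C$ on
\[
\Omega=\{z:\ |\re z-E_m|\le m^{-1/15},\ m^{-1/5}\le\im z\le10\}.
\]
Put $\epsilon=m^{-1/6}$ and let $V''$ be GOE or GUE. Then the correlation functions of $X+\sqrt\epsilon\,V''$ at $E_m$, rescaled by the density $\pi^{-1}\im\nu(E_m+i0)$, converge to those of the sine process. Here $\nu(z)$ is the unique solution of $\nu=\omega_X(z+\epsilon\nu)$ in the upper half plane.

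Write $V=\sqrt{1-\epsilon}\,V'+\sqrt\epsilon\,V''$ with independent copies $V',V''$, and condition on $X=\sqrt{1-\epsilon}\,V'-S$. The trace norm of $S$ is at most $h\sqrt m$. So on $\Omega$ the term $S$ changes $\omega_X$ by at most $hm^{-1/2}(\im z)^{-2}\le hm^{-1/10}$. By the local semicircle law \cite{EY}, with probability tending to one we have $\|X\|\le3+h$, and $\omega_X$ is within $o(1)$ of the Stieltjes transform of the semicircle law, uniformly on $\Omega$. On this event the theorem applies, and Rouch\'e's theorem gives $\nu(E_m+i0)=\zeta+o(1)$. The sine process is determined by its correlation functions, so the convergence holds in law.
\end{proof}

\begin{lemma}\label{limit}
For $n\ge1$ and $y>0$ there is an $i$-invariant $n\times n$ matrix $\mathcal W$, whose law depends only on $n$, $y$ and $\beta$, with the following properties. Almost surely $\im\mathcal W>0$, and $\im\mathcal W_{11}$ has the law of $\rho_y$. If $y_m\to y$ and $B$ is an $m\times n$ matrix of independent Gaussians in $\FF$ with variance $1/m$, independent of $V$, then
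\[
B^*G(y_m)B\ \longrightarrow\ W=\re\zeta+(\im\zeta)\mathcal W\qquad\text{in law}.
\]
\end{lemma}

\begin{proof}
In the eigenbasis of $V-S$,
\[
B^*G(y)B=\im\zeta\,\sum_j\frac{\mathbf g_j\mathbf g_j^*}{x_j-iy},
\]
where the $\mathbf g_j$ are standard Gaussian vectors in $\FF^n$, independent of each other and of the $x_j$. By \eqref{wegner}, $\E\sum_{|x_j|>\ell}x_j^{-2}\le C/\ell$. So Lemma~\ref{sine} shows that, for fixed $y'$, the matrix $B^*(G(y_m)-G(y'))B/\im\zeta$ converges in law to the corresponding absolutely convergent sum over the sine process.

Given $V$, the matrix $B^*G(y')B$ has mean $\omega\cdot1$, and its entries have variance at most $2Q$. By Lemma~\ref{locallaw} it is within $Cy'^{-1/2}+o(1)$ of $\zeta$ in $L^2$. So in the bounded Lipschitz metric, the law of $(B^*G(y_m)B-\re\zeta)/\im\zeta$ is within $Cy'^{-1/2}+o(1)$ of a law that depends only on $n,y,y',\beta$. Letting $y'\to\infty$, we see that it converges, and that the limit $\mathcal W$ is the same for all test sequences. The imaginary part converges directly to $\sum_j\mathbf g_j\mathbf g_j^*\,y/(x_j^2+y^2)>0$. Rotation invariance is inherited from $B$.

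For the M\"obius invariance take $S=0$. Let $B_1$ be the component of $Ve_1$ orthogonal to $e_1$. Let $B_2,\dots,B_n$ be independent Gaussian vectors in $e_1^\perp$, with entries of variance $1/m$. Let $W^-$ be the matrix of the resolvent of the minor on $e_1^\perp$ between the vectors $B_1,\dots,B_n$. Let $W^+$ be the matrix of $G$ between the vectors $e_1,B_2,\dots,B_n$. Then $W^-\to W$ in law by what we have just shown. Also $W^+\to W$ in law. Indeed, $V$ is rotation invariant, so the law of such a matrix depends only on the Gram matrix of the vectors, and the Gram matrices of $B$ and of $(e_1,B_2,\dots,B_n)$ both tend to $1$.

By Schur's formula, the graph of $W^+$ is the image of the graph of $W^-$ under
\[
(q_1,p_1)\mapsto\big(-p_1,\ q_1+(z-V_{11})p_1\big),
\]
with the other coordinates unchanged. In the limit, the law of $W$ is invariant under $\left(\begin{smallmatrix}0&-1\\1&E\end{smallmatrix}\right)$ acting in the first coordinate. This matrix fixes $\zeta$. So the law of $\mathcal W$ is invariant under an element of $\mathrm{SO}(2)$ with trace $E$. That law does not depend on $E\in(-2,2)$, and these elements generate $\mathrm{SO}(2)$. Permuting the coordinates completes the proof.
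\end{proof}

\begin{proof}[Proof of Theorem~\ref{onestep} for the Gaussian model]
We have $(\im\zeta)^2=1-E^2/4$. So after a shift of $E_m$ by $O(1/m)$, we have $G_\kappa=G(y_m)$ with $y_m\to y=\kappa y(E)$.

We first show that the entries $\ip e{Ge'}$, for deterministic unit vectors $e,e'\in\FF^m$, are tight, with asymptotic tail bounds that do not depend on $S$, $e$ or $e'$. By Schur's formula,
\[
|\ip e{Ge}|^{-1}\ge\ip{B_1+f}{(\im G^-)(B_1+f)} .
\]
Here $G^-$ is the resolvent of the minor on $e^\perp$, the vector $B_1$ is Gaussian and independent of $G^-$, and $f$ is deterministic. By Anderson's inequality \cite{An}, the right side is stochastically smallest for $f=0$. In that case it converges in law to $\rho_y\im\zeta>0$. Polarization gives the claim.

Fix $\delta>0$. Let $F$ be the span of $u$ and of the eigenvectors of $S$ whose eigenvalues exceed $\delta$ in modulus. Then $\dim F\le1+h^2/\delta^2$. Let $\tilde S=S_F\oplus S_{F^\perp}$ be the block diagonal part of $S$, and let $\tilde G$ be the corresponding resolvent. We have $S-\tilde S=\delta'(ee'^*+e'e^*)$ for unit vectors $e,e'$ and some $0\le\delta'\le\delta$. So $\ip u{(G-\tilde G)u}$ is $\delta'$ times a sum of two products of entries of $G$ and $\tilde G$. The denominator on the right of \eqref{ratio} is bounded below, and it changes by $O(\delta)$ when $S$ is replaced by $\tilde S$. Since $\delta$ is arbitrary, it suffices to treat $\tilde S$.

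Pass to a subsequence along which $n=\dim F$ is constant, and $S_F$ and $u$ converge in orthonormal coordinates on $F$. By Schur's formula and Lemma~\ref{limit} for the minor on $F^\perp$, the compression of $\tilde G$ to $F$ converges in law to
\[
(-E-W-S_F)^{-1}=W'(1-S_FW')^{-1},\qquad W'=-(E+W)^{-1}.
\]
The matrix $W$ is $\zeta$-invariant, so $W'$ has the same law as $W$. Lemma~\ref{inv}(i) now finishes the proof.
\end{proof}

\subsection{The functions $\Phi$ and $\Phi_m$}

In both models $\rho$ is positive and nonconstant, and Lemma~\ref{inv}(ii) gives
\begin{equation}\label{dual}
\E\rho=1,\qquad\E\rho^\sigma=\E\rho^{1-\sigma}\quad(0\le\sigma\le1).
\end{equation}
In particular $\varphi<1$ and the variables $\sqrt\rho$ are uniformly integrable. So $\Phi$ and $\Phi_m$ are continuous. They vanish at $0+$, because $\rho_y\to0$ as $y\to0$ and $\varrho(a)\to0$ as $a\to1$, almost surely. Lemmas~\ref{locallaw} and \ref{limit} give $\Phi(y)\to1$ as $y\to\infty$.

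The variable $\rho_y$ is the value at $iy$ of a nonconstant positive harmonic function whose law is invariant under real translations. Similarly $\varrho$ is a nonconstant positive harmonic function on the disc whose law is invariant under $a\mapsto e^{i\theta}a$. The Poisson formula and the strict concavity of the square root show that $\Phi$ and $\Phi_m$ are strictly increasing.

To prove \eqref{bessel}, we use the ratio formula \cite{CFS} for a CUE matrix $U$ of size $n$:
\[
\E\frac{|\det(1-aU)|^2}{|\det(1-bU)|^2}=\frac{(1-ab)^2-a^{2n}(a-b)^2}{(1-a^2)(1-b^2)},\qquad0\le a,b<1 .
\]
For $v>0$ take $y'=\sqrt{y^2+vy}$, $a=e^{-2y/n}$ and $b=e^{-2y'/n}$. Note that $|1-ae^{i\theta}|^2=4a(\sin^2\frac\theta2+\sinh^2\frac yn)$. The rescaled eigenangles $n\theta_j/2$ have constant mean density and converge to $\{x_j\}$. Integrating out the $g_j$ and letting $n\to\infty$, we get
\[
\E e^{-v\rho_y}=\E\prod_j\frac{x_j^2+y^2}{x_j^2+y'^2}
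=e^{-2y'}\Big[\cosh2y+\frac{\sinh2y}2\Big(\frac y{y'}+\frac{y'}y\Big)\Big].
\]
Since $\int_0^\infty\xi^{\alpha-1}e^{-(y+v)\xi-y/\xi}\,d\xi=2(y/y')^\alpha K_\alpha(2y')$, this is the Laplace transform of
\[
\sqrt{y/\pi}\;\xi^{-3/2}e^{-y(\xi+1/\xi)}\Big[\cosh2y+\frac{\sinh2y}2\Big(\xi+\frac1\xi-\frac1{2y}\Big)\Big].
\]
This density was found by Efetov and Prigodin \cite{EP}. Integrating $\sqrt\xi$ against it gives \eqref{bessel}.

The average of the square root of the Poisson kernel over the circle of radius $a$ is
\[
\Xi(a)=\tfrac2\pi\sqrt{1-a^2}\,\mathbf K(a),
\]
which decreases in $a$. Hence $\Phi_m(1)=\E\,\Xi(|U_{11}|)$. The variable $|U_{11}|^2$ has the $\mathrm{Beta}(1,\beta m/2)$ law, so $\Phi_m(1)$ increases with $\beta m$. Termwise integration of the series for $\mathbf K$ gives $\Phi_1(1)=2/\pi$ for $\beta=1$ and $\Phi_1(1)=\pi/4$ for $\beta=2$. For $m=1$, the map $r$ is an automorphism of the disc, so $\varrho(a)/\varrho(0)$ is a Poisson kernel in $a$. Averaging over the phase of $a$ gives $\Phi_1(T)=\Phi_1(1)\,\Xi(\sqrt{1-T})$, which is \eqref{elliptic}.

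\section{Propagation along a path}\label{sec-path}

A \emph{chain} of length $L$ starts from a deterministic dissipative matrix $\Sigma_0$ and a vector $u_0\ne0$. It performs $L$ steps with independent potentials. The first input of the $j$-th step is $\Sigma_{j-1}$, its output is $\Sigma_j$, and $u_j=A_1u_{j-1}$. The remaining inputs are called side inputs. They are admissible, and independent of each other and of the potentials. The chain is \emph{Hermitian} if $\eta=0$, $u_0\in\FF^m$, and $\Sigma_0$ and all side inputs are Hermitian.

We write $N_j=N(\Sigma_j,u_j)$. This is well defined, since
\begin{equation}\label{Nbound}
\|(1-\zeta\Sigma)^{-1}\|\le|\zeta|/\im\zeta\qquad\text{for dissipative }\Sigma .
\end{equation}

\begin{prop}\label{iid}
Fix $L$ and $c$. Along a test sequence, consider Hermitian chains with $c$-admissible side inputs and with $\hs{\Sigma_0}$ bounded. Then
\[
\frac{N_L^2}{N_0^2}\to\rho^{(1)}\cdots\rho^{(L)},\qquad
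\frac{\|u_L\|^2}{N_0^2}\to\rho^{(1)}\cdots\rho^{(L-1)}\chi\qquad\text{in law}.
\]
The factors are independent, each $\rho^{(j)}$ has the law of $\rho$, and $\E\chi^{s/2}\le C_s$ for $0<s<1$. The law of $\chi$ does not depend on the chains.
\end{prop}

\begin{proof}
A limit that holds along all test sequences holds uniformly over inputs of bounded Hilbert--Schmidt norm. The norms $\hs{\Sigma_j}$ are tight by \eqref{ap}, and so are those of the side inputs. By successive conditioning it suffices to treat $L=1$.

The resolvent identity gives $J_0^*G_1=(1-\zeta\Sigma_1)^{-1}J_0^*R$, where $G_1$ is $G_\kappa$ at $\kappa=1$. Therefore
\[
N_1=\|tJ_0^*G_1J_1u_0\| .
\]
In the Lorentzian model $\|(1-\zeta S)^{-1}J_1u_0\|=N_0$, since the side inputs act on orthogonal subspaces. In the Gaussian model, with $v=(1-\zeta\Sigma_0)^{-1}u_0$,
\[
(1-\zeta S)^{-1}u_0-v=\zeta(1-\zeta S)^{-1}(S-\Sigma_0)v .
\]
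Given the spectrum of a side input $\Sigma$, rotation invariance shows that the mean of $\|\Sigma v\|^2$ is $\hs\Sigma^2\|v\|^2/m$. So $\|(1-\zeta S)^{-1}u_0\|/N_0\to1$ in probability. The first limit now follows from Theorem~\ref{onestep}.

For the second limit we let $\kappa\to0$. In the Lorentzian model $\|tJ_0^*G_\kappa J_1u_0\|\to\|u_1\|$ almost surely, so the law of $\|u_1\|^2/N_0^2$ does not depend on the data. In the Gaussian model $\|tG_\kappa u_0\|=(1+O(\sqrt\kappa))\|u_1\|$, unless $V-S$ has an eigenvalue within $\sqrt\kappa/m$ of the energy. By \eqref{wegner} this exception has probability $O(\sqrt\kappa)$. Hence the limit is
\[
\chi=\lim_{\kappa\to0}\rho_{\kappa y(E)}/\kappa=y(E)\sum_j|g_j|^2x_j^{-2}.
\]
The moment bound follows from \eqref{ap} and Fatou's lemma, applied with all inputs equal to zero.
\end{proof}

\begin{prop}\label{criteria}
Let $I$ be as in Theorem~\ref{main} or Theorem~\ref{exact}, and let $b>0$. In the Gaussian model let $m$ be sufficiently large.
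\begin{enumerate}
\item[(i)] Suppose $b\varphi>1$ on $I$. For each $E\in I$ there are $L,h,\theta$ with $\theta b^L>1$ and $C_{1/2}h^{-1/2}\le\theta$, such that every Hermitian chain with $\hs{\Sigma_0}\le h$ satisfies
\begin{equation}\label{amplify}
\PP(N_L^2>2N_0^2)\ge3\theta .
\end{equation}
\item[(ii)] Suppose $b\varphi<1$ on $I$. For each $E\in I$ there are $s\in(0,1)$ and $C$, such that every chain with $\eta=0$, of any length $n$, satisfies
\begin{equation}\label{decay}
\E\|u_n\|^s\le Cb^{-n}\|u_0\|^s .
\end{equation}
\end{enumerate}
\end{prop}

\begin{proof}
If a claim failed for arbitrarily large $m$, it would fail along a test sequence with limiting energy $E\in I$. So in both models we may choose the parameters according to $E$ and check the claim along a test sequence.

(i) Let $\tilde\PP$ be the measure under which the $\rho^{(j)}$ are independent with laws tilted by $\sqrt\rho/\varphi(E)$. By \eqref{dual}, $\log\rho$ has mean zero and finite positive variance under $\tilde\PP$. With $Z=\sum_{j\le L}\log\rho^{(j)}$, the central limit theorem gives, for large $L$,
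\[
\pi_L:=\PP(Z>\log2)\ge\varphi(E)^Le^{-\sqrt L/2}\,\tilde\PP(\log2<Z<\sqrt L)\ge c\,\varphi(E)^Le^{-\sqrt L/2}.
\]
Choose $L$ so that $\theta=\pi_L/4$ satisfies $\theta b^L>1$, and then choose $h$. By Proposition~\ref{iid}, the lower limit of the probability in \eqref{amplify} is at least $4\theta$.

(ii) Choose $s<1$ with $b\,\E\rho^{s/2}<1$. First consider Hermitian chains with $\|u_0\|=1$, arbitrary $\Sigma_0$, and $3C_{1/2}$-admissible side inputs. By \eqref{ap} and \eqref{Nbound}, $\hs{\Sigma_1}$ is tight and $\E N_1^s\le C$. Iterating \eqref{ap} with an exponent in $(s,1)$ shows that $\|u_L\|^s$ is uniformly integrable. Apply Proposition~\ref{iid} conditionally on the first step. We get
\[
\limsup\E\|u_L\|^s\le C\,(\E\rho^{s/2})^{L-2},
\]
where $C$ does not depend on $L$. Fix $L$ so that the right side is less than $\frac12b^{-L}$. Then eventually $\E\|u_L\|^s\le b^{-L}\|u_0\|^s$ for all these chains. The factor $\frac12$ allows $u_0$ to be complex when $\beta=1$.

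Now let the inputs be dissipative. The vector $u_L$ is a linear function of the inverse of the block tridiagonal matrix of the path, whose diagonal blocks contain $\Sigma_0$ and the side inputs. Apply Lemma~\ref{cauchy} to these inputs one at a time. Replacing each input $\Sigma$ by $\re\Sigma+w\im\Sigma$, with independent Cauchy variables $w$, can only increase $\E\|u_L\|^s$. The new side inputs are Hermitian, and they are $3C_{1/2}$-admissible because $\E(1+|w|)^{1/2}<3$. So the same bound holds for every chain of length $L$ with $\eta=0$. Cutting a longer chain into pieces of length $L$, and using \eqref{ap} for the remainder, gives \eqref{decay}.
\end{proof}

\section{An instability analysis}\label{sec-inst}

In this section $m$ and $E$ are fixed, and $L,h,\theta$ are as in Proposition~\ref{criteria}(i). We measure the dissipation in $\Sigma$ by
\[
q(\Sigma)=\max\{N(\Sigma,u)^2:\ u\in\FF^m,\ uu^*\le\im\Sigma\}.
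\]
By \eqref{Nbound},
\begin{equation}\label{qbound}
(1+|\zeta|\,\|\Sigma\|)^{-2}\|\im\Sigma\|\le q(\Sigma)\le C\|\im\Sigma\| .
\end{equation}
The next lemma passes from \eqref{amplify} to the nonlinear recursion. If all inputs are nearly Hermitian, the linear approximation applies. If one of them is not, it supplies the dissipation itself.

\begin{lemma}\label{block}
There is $\varepsilon>0$ such that every chain with $0\le\eta\le\varepsilon$ and $\hs{\Sigma_0}\le h$ satisfies
\[
\PP\big(q(\Sigma_L)\ge\min\{2q(\Sigma_0),\varepsilon\},\ \hs{\Sigma_L}\le h\big)\ge\theta .
\]
\end{lemma}

\begin{proof}
By \eqref{ap}, $\PP(\hs{\Sigma_L}>h)\le\theta$. So if the lemma fails, there are $\varepsilon_k\to0$ and chains with $\eta_k\le\varepsilon_k$ for which the events
\[
\mathcal E_k=\big\{q(\Sigma^k_L)\ge\min\{2q(\Sigma^k_0),\varepsilon_k\}\big\}
\]
have probability at most $2\theta$. Since $\theta\le\frac13$, this forces $q(\Sigma_0^k)>0$. We take $u_0^k$ to be a maximizer for $q(\Sigma_0^k)$.

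Pass to a subsequence along which the numbers of side inputs are constant, the isometries, $\Sigma^k_0$ and $u^k_0/\|u^k_0\|$ converge, and the side inputs converge in law. By Skorokhod's theorem we may assume that the side inputs converge almost surely and that all the chains use the same potentials. The limit is a chain with $\eta=0$. All of its inverses exist almost surely, so $\Sigma_L^k$ and $u^k_L/\|u_0^k\|$ converge almost surely to its outputs.

Replace $\Sigma_0$ and each side input of the limit chain by its real part. This gives a Hermitian chain. Let $\mathcal E$ be the event \eqref{amplify} for it. We claim that, almost surely on $\mathcal E$, the event $\mathcal E_k$ occurs for all large $k$.

Suppose that $\Sigma_0$ or a side input of the limit chain is not Hermitian. By Lemma~\ref{apriori}, almost surely $\Sigma_L$ is not Hermitian either. Then $\liminf q(\Sigma^k_L)>0$ by \eqref{qbound}, while $\varepsilon_k\to0$.

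Suppose instead that they are all Hermitian, so that the two chains coincide. By \eqref{flux}, $\im\Sigma^k_L\ge u^k_L(u^k_L)^*$. For $\beta=1$ the left side is a real matrix, so the inequality remains true when $u^k_L$ is replaced by its entrywise real part. This replacement does not change the limit, which is real. In both classes we obtain
\[
\liminf_k\,q(\Sigma^k_L)/q(\Sigma^k_0)\ge N_L^2/N_0^2>2\qquad\text{on }\mathcal E .
\]
This proves the claim. Fatou's lemma then gives $\liminf\PP(\mathcal E_k)\ge3\theta$, a contradiction.
\end{proof}

We now combine many paths by the second moment and flow method of Lyons \cite{Ly}.

\begin{theorem}\label{instab}
Suppose that $1<b<\br(\TT)$, that $E$ is regular, and that the conclusion of Proposition~\ref{criteria}(i) holds at $E$. Then $\im S_0(E+i0)\ne0$ almost surely.
\end{theorem}

\begin{proof}
Choose a child $o$ of the root whose subtree has branching number $\br(\TT)$. By the max-flow min-cut theorem there is a unit flow $\psi\ge0$ from $o$ to infinity with $\psi(x)\le Cb^{-|x|}$. That is, $\psi(o)=1$, and $\psi(x)$ is the sum of $\psi$ over the children of $x$. Let $\Lambda_k$ be the set of vertices $kL$ generations below $o$ at which $\psi>0$. Then
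\begin{equation}\label{energy}
\sum_{x\in\Lambda_k}\psi(x)^2\le Cb^{-kL}.
\end{equation}

Fix $0<\eta\le\varepsilon$. At every vertex $x\ne0$ we have $\|\Sigma_x\|\le t^2/\eta$ and
\[
\im\Sigma_x\ge\eta t^2\big(\|V(x)\|+|z|+Dt^2/\eta\big)^{-2}.
\]
So there is $q_*>0$, depending on $\eta$ but not on $x$, with $\PP(q(\Sigma_x)\ge q_*)\ge\frac56$. Choose $n$ with $2^nq_*\ge\varepsilon$. For $x\in\Lambda_k$ and $0\le k\le n$ put
\[
\mathcal C_x=\big\{q(\Sigma_x)\ge\min\{2^{n-k}q_*,\varepsilon\},\ \hs{\Sigma_x}\le h\big\},\qquad p_x=\PP(\mathcal C_x).
\]
Then $p_x\ge\frac56-\theta\ge\frac12$ on $\Lambda_n$.

Let $x\in\Lambda_k$ with $k<n$. Let $x'$ range over the descendants of $x$ in $\Lambda_{k+1}$, and put $P=\sum p_{x'}$. The events $\mathcal C_{x'}$ are independent. Given $\Sigma_{x'}$, the path from $x'$ up to $x$ is a chain of length $L$. So Lemma~\ref{block} gives $\PP(\mathcal C_x\cap\mathcal C_{x'})\ge\theta p_{x'}$. The variable $Z=\sum1_{\mathcal C_x\cap\mathcal C_{x'}}$ therefore satisfies $\E Z\ge\theta P$ and $\E Z^2\le\E Z+P^2$. Two applications of the Cauchy--Schwarz inequality give
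\[
\frac{\psi(x)^2}{p_x}\le\psi(x)^2\frac{\E Z^2}{(\E Z)^2}
\le\frac{\psi(x)^2}{\theta^2}+\frac{\psi(x)^2}{\theta P}
\le\frac{\psi(x)^2}{\theta^2}+\frac1\theta\sum_{x'}\frac{\psi(x')^2}{p_{x'}} .
\]
Iterating this and using \eqref{energy}, we find
\[
1/p_o\le C\sum_{k\ge0}(\theta b^L)^{-k}<\infty ,
\]
uniformly in $\eta$. By \eqref{qbound}, the event $\im\Sigma_o(E+i0)\ne0$ has positive probability.

By \eqref{flux} and Lemma~\ref{apriori}, for each $n$ this event agrees almost surely with the event that $\im\Sigma_x(E+i0)\ne0$ for some $x$ lying $n$ generations below $o$. So it is a tail event, and it has probability one. Finally $\im S_0\ge J_{0o}(\im\Sigma_o)J_{0o}^*$.
\end{proof}

\section{Proofs of the main theorems}\label{sec-proofs}

We prove Theorems~\ref{main} and \ref{exact} together. Any vertex can serve as the root, and the lower bound on $m$ in Proposition~\ref{criteria} does not depend on this choice. So it suffices to study the spectral measures of the vectors $\delta_0\otimes e_j$, $1\le j\le M$. Their sum $\mu$ has Stieltjes transform $\Tr R_0$.

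\begin{proof}[Proof of (i)]
Choose $b<\br(\TT)$ with $b\varphi>1$ on $I$. By Theorem~\ref{instab} and Fubini's theorem, almost surely $\im S_0(E+i0)\ne0$ for almost every $E\in I$. The density of $\mu_{\mathrm{ac}}$ is $\pi^{-1}\Tr R_0(\im S_0)R_0^*$, so it is positive almost everywhere on $I$. In particular $I\subset\sigma(H)$.

To exclude singular spectrum, fix the potentials away from the root, and write $\mu^V$ for the measure $\mu$ when $V(0)=V$. If all eigenvalues of an $M\times M$ matrix $X$ lie in the open lower half plane, then
\begin{equation}\label{average}
\int_\RR\im\Tr(X+v)^{-1}\,dv=\pi M .
\end{equation}
With $X=V-z-S_0(z)$ and $\im z>0$, this shows that $\int\mu^{V+v}\,dv$ is $M$ times Lebesgue measure.

Now take $X=V-E-S_0(E+i0)$. An eigenvector of $X$ with a real eigenvalue lies in the proper subspace $\ker\im S_0$, and it is an eigenvector of $V-\re S_0$. For almost every $V$ there is no such vector. So \eqref{average} also holds for almost every pair $(E,V)$ with $E\in I$. Hence, for almost every $V$,
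\[
\int\mu^{V+v}_{\mathrm{ac}}(I)\,dv=M|I|=\int\mu^{V+v}(I)\,dv .
\]
It follows that $\mu^V$ has no singular part in $I$ for Lebesgue almost every $V$. Since $V(0)$ has a density, this proves (i).
\end{proof}

\begin{proof}[Proof of (ii)]
Choose $b>\br(\TT)$ with $b\varphi<1$ on $I$. Let $E\in I$ be regular and let $\Pi$ be a minimal cutset. The component of the root in $\TT\setminus\Pi$ is finite. So iterating \eqref{flux} at $E+i0$ gives
\[
\im R_0=\sum_{x\in\Pi}\mathcal B_x(\im\Sigma_x)\mathcal B_x^* .
\]
Condition on $\Sigma_x$, apply \eqref{decay} to the columns of $(\im\Sigma_x)^{1/2}$, and use \eqref{ap} for $R_0$ and $\Sigma_x$. We obtain
\[
\E\|\im R_0\|^{s/2}\le\sum_{x\in\Pi}\E\|\mathcal B_x(\im\Sigma_x)^{1/2}\|^s\le C\sum_{x\in\Pi}b^{-|x|}.
\]
The infimum of the right side over $\Pi$ is zero. So $\im R_0(E+i0)=0$ almost surely for almost every $E\in I$, and $\mu_{\mathrm{ac}}(I)=0$ almost surely.
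\end{proof}

\begin{proof}[Proof of (iii)]
Choose $b>\gr(\TT)$ with $b\varphi<1$ on $I$, and let $E\in I$ be regular. By \eqref{product}, \eqref{decay} and \eqref{ap},
\[
\sum_x\E\|G(0,x;E+i0)\|^s\le C\sum_xb^{-|x|}<\infty .
\]
So almost surely the function $f(x)=G(0,x;E+i0)^*e_j$ is square summable. It solves $(H-E)f=\delta_0\otimes e_j$ pointwise. It lies in the domain of $H$, because the hopping term is bounded. Hence the spectral measure $\mu_j$ of $\delta_0\otimes e_j$ almost surely satisfies
\[
\int(E'-E)^{-2}\,d\mu_j(E')<\infty\qquad\text{for almost every }E\in I .
\]
By the theorem of Simon and Wolff \cite{SW}, this condition implies that $\mu_j$ is pure point in $I$ after almost every real shift of the entry $V(0)_{jj}$. Since $V(0)$ has a density, (iii) follows.
\end{proof}

For Corollary~\ref{cassini}, exhaust the sets $\{T>T_c\}$ and $\{T<T_c\}$ by countably many compact intervals. The remaining set $\{T=T_c\}$ has at most four points, so it carries no continuous spectrum.

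\end{document}
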